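\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Infinitely many minimal spheres and disks]{Infinitely Many Minimal Spheres and Free Boundary Minimal Disks}
\author{Claude}
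\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nondegenerate unstable minimal two-sphere, in any codimension, is accumulated by immersed minimal two-spheres of unbounded area, and we prove a corresponding result for free boundary disks. It follows that a generic convex body of $\R^n$, $n\geq 3$, contains infinitely many free boundary minimal disks, and that every bumpy three-sphere contains infinitely many minimal two-spheres. The new surfaces consist of a central copy of the given one, joined by $K$ catenoidal necks to $K$ further copies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since Douglas and Rad\'o, the Dirichlet energy has been the main tool for producing minimal surfaces of a given topological type. Sacks and Uhlenbeck \cite{SU} used it to find a branched minimal two-sphere in every closed manifold whose universal cover is not contractible. Struwe \cite{St} and Fraser \cite{F} obtained free boundary minimal disks, in particular in every smooth convex body of $\R^n$. Colding and Minicozzi \cite{CM} for spheres, then Laurain and Petrides \cite{LP} and Lin, Sun and Zhou \cite{LSZ} for disks, proved that such surfaces realize the min-max width.\\

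These spheres and disks are the two-dimensional analogues of closed geodesics, and the next question is how many there are. A generic metric on a simply connected closed manifold has infinitely many closed geodesics \cite{Ra}, and a proof for every metric on $\mathbb{S}^n$ has recently been announced \cite{OA}. If the topology is left free, every closed three-manifold contains infinitely many minimal surfaces \cite{IMN,So}. For spheres and disks, the general lower bounds known to us are finite and concern dimension three: see Wang--Zhou \cite{WZ} for four embedded spheres, and Haslhofer--Ketover \cite{HK2} and Sarnataro--Stryker--Wang--Zhou \cite{SSWZ} for embedded disks. The obstacle in a min-max approach is that the higher critical values may be achieved by branched covers and bubble trees of surfaces already found. Indeed, in the round $\mathbb{S}^3$ and in the unit ball of $\R^n$, the only minimal spheres and disks are the equatorial ones and their covers \cite{Al,Ni,FS}.

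We prove that generically there are infinitely many. Below, \emph{convex body} means a compact domain with smooth boundary and positive definite second fundamental form. Bodies and metrics carry the $C^\infty$ topology, and surfaces are counted as distinct only if their images are distinct.

\begin{theo}\label{thconvex}
Let $n\geq 3$. There is an open and dense set of convex bodies of $\R^n$, each of which contains infinitely many immersed free boundary minimal disks.
\end{theo}

\begin{theo}\label{thsphere}
Every bumpy metric on $\mathbb{S}^3$ admits infinitely many immersed minimal two-spheres. The same conclusion holds for an open and dense set of metrics on $\mathbb{S}^3$ and, if $n\geq 4$, for an open and dense subset of the metrics with positive isotropic curvature on $\mathbb{S}^n$.
\end{theo}

Both statements come from Theorem \ref{main}, which needs no curvature or topological assumption on the ambient manifold: one nondegenerate unstable minimal sphere forces infinitely many minimal spheres in each of its neighborhoods, and similarly for disks. The hypothesis can be checked on examples.

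\begin{cor}\label{ellipsoid}
Let $\Omega\subset\R^n$ be a solid ellipsoid with semi-axes $a_1\leq\dots\leq a_n$. If $n\geq3$ and $a_2<a_3$, then $\Omega$ contains infinitely many immersed free boundary minimal disks. If $n\geq 4$ and $a_3<a_4$, then $\partial\Omega$ contains infinitely many immersed minimal two-spheres.
\end{cor}

Embedded non-planar examples were known in sufficiently elongated ellipsoids \cite{HK1,BP,Pe,Ta}. The corollary applies arbitrarily close to the ball, so the uniqueness theorems quoted above do not survive perturbation in the class of immersions.\\

Our construction belongs to the circle of ideas around the doublings of Kapouleas \cite{Ka} and Kapouleas--McGrath \cite{KM}, where catenoidal necks are governed by the Green function of the Jacobi operator. The closest work is that of Chu and Stern \cite{CS}. They double a surface of index one in a generic three-manifold, and the idea of locating the necks by minimizing a Coulomb-type energy is theirs. A doubling with $K$ necks has genus at least $K-1$. Our observation is that only one of the two sheets needs many necks. We give each neck its own copy of the second sheet, so that the sheets form a tree and the topology does not change. We also have to deal with arbitrary index and codimension, where the charges are vectors and may attract each other. For this we adapt a separation argument of Lieb for Coulomb gases, see \cite{RS}. The analysis is a variational Lyapunov--Schmidt reduction, in the tradition of \cite{Rey}.\\

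Two cases are not treated here. We say nothing when all the minimal spheres or disks are degenerate. For $n\geq4$, the curvature condition in Theorem \ref{thsphere} is used only to get one unstable sphere, but we do not know how to remove it.\\

Organization of the paper: Section 2 contains the main theorem and a sketch of its proof. Section 3 introduces the Green function. In Section 4 we find the position of the necks, and in Section 5 we perform the gluing. The main theorem is proved in Section 6, and the results above in Section 7. The appendix removes branch points by perturbing a convex body.

\section{Main theorem and sketch of the proof}

Let $(N,g)$ be a smooth Riemannian manifold of dimension $n\geq3$. We treat two cases together. The set $\Gamma$, of dimension $d$, is where the necks will be placed.
\begin{enumerate}[(a)]
\item $\Sigma=\mathbb{S}^2$, $\Gamma=\Sigma$, $d=2$, $\theta=2\pi$ and $\KK=\C$.
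\item $\Sigma=\overline{\D}$, $\Gamma=\partial\D$, $d=1$, $\theta=\pi$ and $\KK=\R$. A smooth hypersurface $M\subset N$ is given. All maps send $\partial\Sigma$ into $M$, and all vector fields along them are tangent to $M$ on $\partial\Sigma$.
\end{enumerate}
The critical points of $E(U)=\frac12\int_\Sigma|dU|^2$ are conformal, since $\Sigma$ carries no nonzero holomorphic quadratic differential which is real on $\partial\Sigma$. If they are not constant, they are branched minimal spheres or branched free boundary minimal disks.

Let $u$ be a critical point which is an immersion. We set $\gamma=u^*g$ and denote by $\nu$ the normal bundle and by $\bn$ the outward conormal. The second variation of the area on sections of $\nu$ has the form
$$Q(X,X)=\int_\Sigma\left(|\nabla X|^2-\langle \mathcal{V}X,X\rangle\right)-\int_{\partial\Sigma}\II(X,X),$$
where $\mathcal V$ is a smooth symmetric endomorphism and $\II$ is the second fundamental form of $M$.

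\begin{defi}
We say that $u$ is \emph{nondegenerate} if $Q$ has no kernel. We say that it is \emph{unstable along $\Gamma$} if $Q(X,X)<0$ for some smooth $X$, which in case (b) is required to solve $\Delta X+\mathcal VX=0$ in $\D$.
\end{defi}

In case (a) this is the usual instability. In case (b) it is automatic in a convex body, see Section 7.

\begin{theo}\label{main}
Let $u$ be an immersed minimal sphere, or an immersed free boundary minimal disk, which is nondegenerate and unstable along $\Gamma$. There is $c>0$ such that, for every large integer $K$, there exists an immersed minimal sphere, respectively an immersed free boundary minimal disk, $U_K$ with
$$(K+1)\Area(u)-e^{-cK}<\Area(U_K)<(K+1)\Area(u).$$
Its image lies within distance $e^{-cK}$ of $u(\Sigma)$.
\end{theo}

We now describe the proof.\\

\textit{STEP 1: The reduced energy.} We attach $K$ copies of $u$ with reversed orientation, the leaves, to a central copy at points $p_1,\dots,p_K\in\Gamma$. The $i$-th neck has a conformal parameter $\lambda_i$, an offset $y_i$ between its two ends, and a flux $\tau_i$. Since $u$ is nondegenerate, each sheet can absorb the fluxes acting on it. Eliminating all other variables leaves an explicit function $\Phi(p,\tau,y,\lambda)$, up to a small error (Proposition \ref{reduction}).\\

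\textit{STEP 2: A gas of vector charges.} Write $\tau_i=tq_i$ with $\sum|q_i|^2=1$. The function $\Phi$ is nondegenerate in all the variables except $(p,q)$. In these it reduces to a Coulomb energy $W(p,q)$, and the size of the necks is $t=e^{(W-1)/2}$. The instability of $u$ gives $\min W\leq -cK$, so the necks are exponentially small.\\

\textit{STEP 3: Separation.} Almost minimizers of $W$ have polynomially separated points and comparable charges (Proposition \ref{separation}). Hence every estimate in the gluing may lose a power of $K$, and an extremum of the reduced energy survives the error terms.

\section{The Green function}

Let $\Exp$ be the exponential map of an auxiliary metric for which $M$ is totally geodesic. For $p\in\Gamma$, let $z=z_p$ be a M\"obius coordinate on $\Sigma$ which sends $p$ to $0$ and $-p$ to $\infty$, and is isometric at $p$ for $\gamma$. In case (b) it takes values in the upper half-plane. In case (a) it is unique up to a rotation, and nothing below depends on this choice. We identify $\C$ with $du(T_p\Sigma)$, and we set
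$$V_p=\KK\oplus\nu_p\subset T_{u(p)}N,\qquad \bx=\bx_p=\Exp_{u(p)}^{-1}.$$
In the chart $\bx$, the metric is Euclidean up to $O(|\bx|)$, we have $\bx\circ u=z+O(|z|^2)$, and in case (b) $M$ is the hyperplane $V_p$. Near $p$, vector fields are always written in this chart.

Let $b$ be the density of the Hessian of $X\mapsto E(\Exp_uX)$ at $0$. It is $\langle\nabla X,\nabla Y\rangle$ plus terms with at most one derivative. Near $p$, with respect to the Lebesgue measure of $z$,
\begin{equation}\label{density}
b(X,Y)=\nabla X\cdot\nabla Y+O\left(|z||\nabla X||\nabla Y|+|X||\nabla Y|+|\nabla X||Y|+|X||Y|\right).
\end{equation}
Let $\mathfrak g$ be the space of conformal vector fields of $\Sigma$ tangent to $\partial\Sigma$, and let $Z_1,\dots,Z_{3d}$ be an $L^2(\gamma)$-orthonormal basis of $du(\mathfrak g)$. We set
$$\Pi X=\Big(\int_\Sigma\langle X,Z_k\rangle\Big)_k,\qquad \mathcal B(X,Y)=\int_\Sigma b(X,Y)+\Pi X\cdot\Pi Y.$$

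\begin{lem}\label{green}
The form $\mathcal B$ is nondegenerate. For $p\in\Gamma$ and $f\in V_p$, define $\bG(\cdot,p)f$ by $\mathcal B(\bG(\cdot,p)f,Y)=\theta\langle f,Y(p)\rangle$ for all smooth $Y$. Then
\begin{equation}\label{pole}
\bG(z,p)f=f\log\frac1{|z|}+R(p)f+O(|z|^{1/2}|f|),
\end{equation}
uniformly in $p$, and the remainder has the same bound after applying $|z|^k\nabla^k$. The endomorphism $R(p)$ of $V_p$ is $\frac12$-H\"older in $p$. The normal-normal block $G$ of $\bG$ is $\theta$ times the Green function of $Q$.
\end{lem}

{\it Proof of Lemma \ref{green} :}\\

We use the comparison between energy and area from \cite{EM}. Let $\eta(X)$ be the trace-free part of the variation of the induced metric in the direction $X$. The function $E-\Area$ is nonnegative and vanishes at $u$, and the area is invariant under reparametrization. Therefore
\begin{equation}\label{EMid}
\int_\Sigma b(X,X)=Q(X^\perp,X^\perp)+\frac12\int_\Sigma|\eta(X)|^2.
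\end{equation}
On tangential fields, $\eta$ is the conformal Killing operator. Its kernel is $\mathfrak g$, and it is onto because its cokernel consists of holomorphic quadratic differentials real on $\partial\Sigma$.

Suppose that $\mathcal B(X,\cdot)=\mu$, where $\mu$ is a smooth normal source. Testing with $du(\mathfrak g)$ gives $\Pi X=0$. Testing with tangential fields then gives $\eta(X)=0$, so that $Q(X^\perp,\cdot)=\mu$. For $\mu=0$ we get $X=0$. For general $\mu$ we get the statement on $G$.

Let $\beta$ be a cut-off function near $p$. By \eqref{density}, the linear form $Y\mapsto\mathcal B(\beta f\log\frac1{|z|},Y)-\theta\langle f,Y(p)\rangle$ is bounded on $W^{1,s}$ for every $s>1$. Hence $\bG(\cdot,p)f-\beta f\log\frac1{|z|}$ is bounded in $W^{1,s}$ for every $s<\infty$, and so in $C^{3/4}$. Rescaled elliptic estimates on dyadic annuli give the bounds on the derivatives.

Finally, choose smooth maps $\mathcal I(x,p):V_p\to V_x$ with $\mathcal I(x,p)^*=\mathcal I(p,x)$ and $\mathcal I(p,p)=\mathrm{Id}$. The kernel $\bG(x,p)+\log\dist(x,p)\,\mathcal I(x,p)$ on $\Gamma\times\Gamma$ is symmetric, and uniformly $\frac12$-H\"older in $x$. It is therefore jointly H\"older, and $R$ is its value on the diagonal.
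\hfill$\diamondsuit$

\section{Position of the necks}

In this section $C$ and $c$ denote positive constants independent of $K$. We set
$$\rho=K^{-\frac1d-\frac1{10}},\qquad r=K^{-\frac1d-\frac1{20}}.$$
Let $\mathcal K$ be the compact set of pairs $(p,q)$ such that $p_i\in\Gamma$, $q_i\in\nu_{p_i}$, $\dist(p_i,p_j)\geq\rho$ for $i\neq j$, and $|q|^2:=\sum_{i=1}^K|q_i|^2=1$. On $\mathcal K$ we define the continuous function
\begin{equation}\label{defW}
\begin{split}
W(p,q)={}&\sum_{i\neq j}\langle q_i,G(p_i,p_j)q_j\rangle\\
&+\sum_i\Big(2\langle q_i,R(p_i)q_i\rangle+|q_i|^2\big(1+\log4-\log|q_i|^2\big)\Big),
\end{split}
\end{equation}
and we set $L=-\min_{\mathcal K}W$.

\begin{prop}\label{separation}
For $K$ large, $cK\leq L\leq CK\log K$. Moreover, every point of
$$\mathcal R=\{(p,q)\in\mathcal K\,;\ W(p,q)\leq -L+K^{-2}\}$$
satisfies $\dist(p_i,p_j)>2\rho$ for $i\neq j$, and $|q_i|\geq\frac12K^{-1/2}$ for all $i$.
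\end{prop}

{\it Proof of Proposition \ref{separation} :}\\

The Green function of $Q$ is bounded by $C(1+|\log\dist|)$, and its gradient by $C/\dist$. The second sum in \eqref{defW} is $O(\log K)$. Since $(\sum|q_i|)^2\leq K$, we get $L\leq CK\log K$.

There is a smooth section $\mu$ of $\nu|_\Gamma$ with $\iint_{\Gamma\times\Gamma}\langle\mu,G\mu\rangle<0$. Indeed, take $X$ with $Q(X,X)<0$ as in the definition, and let $\mu=-\Delta X-\mathcal VX$ in case (a) and $\mu=\nabla_\bn X-\II X$ in case (b). The double integral is then $\theta Q(X,X)$. Now take asymptotically equidistributed points $p_i$ with mutual distances at least $cK^{-1/d}$, and take $q_i$ proportional to $\mu(p_i)$. Then $W/K$ converges to a negative number, so $L\geq cK$.

Fix $(p,q)\in\mathcal R$ and an index $i$. We set
$$m=\max_j|q_j|\geq K^{-1/2},\qquad \Lambda=Lm,\qquad h_i=\sum_{j\neq i}G(\cdot,p_j)q_j .$$

\textit{STEP 1: Moving one charge.} Let $x\in\Gamma$ be at distance at least $\rho$ from all $p_j$, $j\neq i$, and let $v\in\nu_x$ with $|v|\leq 2m$. We claim that
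\begin{equation}\label{onebody}
2\langle v,h_i(x)\rangle+L|v|^2\geq 2\langle q_i,h_i(p_i)\rangle+L|q_i|^2-Cm^2\log K,
\end{equation}
and that the error is only $Cm^2$ if $|v|=|q_i|$. To see this, consider the function $|q|^2(W(p,q/|q|)+L)$. It is nonnegative, and at most $K^{-2}\leq m^2$ at our configuration. It is the sum of a quadratic form and of $|q|^2\log|q|^2-\sum|q_j|^2\log|q_j|^2$. When $(p_i,q_i)$ is replaced by $(x,v)$, the latter expression changes by $O(m^2\log K)$, and it does not change if $|v|=|q_i|$. This proves the claim.

Take $x=p_i$, and move $q_i$ by the distance $m\sqrt{\log K/L}$ in the direction opposite to $Lq_i+h_i(p_i)$. As $i$ is arbitrary, we obtain for every $j$
\begin{equation}\label{EL}
|Lq_j+h_j(p_j)|\leq Cm\sqrt{L\log K}=o(\Lambda).
\end{equation}

\textit{STEP 2: Smearing the charges.} Let $B_j=\{|z_{p_j}|<r\}$, and let $\bar q_j$ be the extension of $q_j$ by parallel transport along the rays of $z=z_{p_j}$. Define $k_j$ by
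$$Q(k_j,Y)=\frac2{r^2}\int_{B_j}\langle\bar q_j,Y\rangle\quad\hbox{for all }Y,$$
where the integral is taken with respect to the Lebesgue measure of $z$. Then $k_j\in W^{2,s}$ for all $s<\infty$, $|k_j|\leq Cm\log K$ and $|\nabla k_j|\leq Cm/\max(r,\dist(\cdot,p_j))$.

Let $\psi_j=\log\frac{|z|}r+\frac12\big(1-\frac{|z|^2}{r^2}\big)$ on $B_j$ and $\psi_j=0$ elsewhere. We have $\psi_j\leq 0$, and in the flat coordinate $-\Delta\psi_j=2r^{-2}\mathbf 1_{B_j}-\theta\delta_{p_j}$. As $\bar q_j$ is radially parallel, $Q(k_j-G(\cdot,p_j)q_j-\psi_j\bar q_j,\cdot)$ is given by densities on $\Sigma$ and $\partial\Sigma$ bounded by $Cm|\psi_j|$. So this difference is $O(mr^d\log K)$. Since $Kr^d\log K\to0$, the sum $H_i=\sum_{j\neq i}k_j$ satisfies, uniformly,
\begin{equation}\label{smear}
H_i=h_i+\sum_{j\neq i}\psi_j\bar q_j+o(m).
\end{equation}

For $l\geq2$, the $l$-th nearest $p_j$ to any given point is at distance at least $c\rho\, l^{1/d}$. Hence
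$$|H_i|\leq C\Lambda\log K,\qquad|\nabla H_i|\leq C\Lambda K^{1/10}\log K .$$
In particular $H_i$ varies by $o(\Lambda)$ on balls of radius $2K^{-1/5}$. Each point lies in at most $CK^{d/20}$ of the $B_l$, and $H_i-H_j=O(m\log K)$. So \eqref{EL} and \eqref{smear} give, for all $j$,
\begin{equation}\label{align}
Lq_j=-H_i(p_j)+o(\Lambda).
\end{equation}
Thus nearby charges are almost equal.\\

\textit{STEP 3: The maximum of the potential is away from the charges.} Let $x_*$ maximize $f=|H_i|^2$ on $\Gamma$. By \eqref{align}, $|H_i(x_*)|\geq(1-o(1))\Lambda$. We claim that $x_*\notin B_j$ for $j\neq i$. Suppose the contrary. We have
$$\Delta f\geq-C\Lambda^2\log^2K-\frac4{r^2}\sum_{l\neq i}\omega_l\mathbf 1_{B_l}\langle\bar q_l,H_i\rangle,$$
where $\omega_l=1+O(r)$ is a conformal factor. If $\dist(p_l,x_*)\leq K^{-1/5}$, then $-\langle\bar q_l,H_i\rangle\geq\Lambda m/2$ on $B_l$, by \eqref{align}.

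In case (a), $\Lambda m/r^2\gg\Lambda^2\log^2K$. So $f$ is strictly subharmonic near its maximum, which is absurd.

In case (b), let $P$ be the Poisson kernel of $\Sigma$ with pole $x_*$. It is comparable to $\dist(\cdot,\partial\Sigma)/\dist(\cdot,x_*)^2$. The harmonic extension of $f|_{\partial\Sigma}$ is maximal at $x_*$, so $\partial_\bn f(x_*)\geq\int_\Sigma P\Delta f$. In this integral, $B_j$ contributes at least $c\Lambda m/r=c\Lambda mK^{21/20}$, and the other nearby half-balls have nonnegative contributions. Those with $\dist(p_l,x_*)>K^{-1/5}$ contribute at most $C\Lambda m\,rK^{7/5}\log K$ in absolute value, in total. On the other hand, the boundary condition gives
$$\partial_\bn f=2\II(H_i,H_i)\leq C\Lambda^2\log^2K\leq C\Lambda mK\log^3K .$$
These bounds are incompatible for $K$ large.\\

\textit{STEP 4: Conclusion.} By STEP 3 we may use $x=x_*$ in \eqref{onebody}, and $h_i(x_*)=H_i(x_*)+o(m)$ by \eqref{smear}. Take $v$ of length $m$, opposite to $h_i(x_*)$. The left side of \eqref{onebody} is at most $-(1-o(1))Lm^2$. By \eqref{EL}, the right side is $-L|q_i|^2+o(Lm^2)$. Hence $|q_i|\geq(1-o(1))m$.

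Suppose now that $\dist(p_i,p_j)\leq2\rho$ for some $j\neq i$, so that $\psi_j(p_i)\leq-c\log K$. By \eqref{align}, $\langle q_i,\bar q_l(p_i)\rangle\geq m^2/2$ whenever $p_i\in B_l$. Then \eqref{smear} gives
$$\langle q_i,h_i(p_i)\rangle\geq-|q_i||H_i(x_*)|+cm^2\log K .$$
This contradicts \eqref{onebody} with $v$ of length $|q_i|$, opposite to $h_i(x_*)$.
\hfill$\diamondsuit$

\section{Gluing procedure and reduced energy}

We set $\eps=e^{-L/2}$. \emph{In this section and the next one, $A\lesssim B$ and $A=O(B)$ mean that $|A|\leq K^CB$ for $K$ large, with $C$ independent of $K$ and of the parameters.} By Proposition \ref{separation}, $\log(1/\eps)=O(1)$, and any positive power of $\eps$ absorbs any power of $K$.

Let $\mathcal A$ be the set of parameters $a=(p_i,\tau_i,y_i,\lambda_i)_{1\leq i\leq K}$ with $p_i\in\Gamma$, $\tau_i\in V_{p_i}$, $y_i,\lambda_i\in\KK$, such that $\RE\lambda_i>0$ and
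$$\dist(p_i,p_j)>\rho\ \ (i\neq j),\qquad|\tau_i|,|y_i|<K^2\eps,\qquad K^{-2}\eps^2<|\lambda_i|<K^2\eps^2 .$$

\subsection{A penalized energy}

Fix $a\in\mathcal A$. When working on the $i$-th neck we often drop the index $i$. With $z=z_{p_i}$, we set
$$z=|\lambda|^{1/2}e^{s+\sqrt{-1}\vartheta},\qquad w=\bar\lambda/\bar z,\qquad 0\leq\vartheta\leq\theta .$$
Let $\phi_i$ be the anti-M\"obius transformation $z\mapsto y+w$ of $\Sigma$, and let $\phi_0=\mathrm{id}$. We split $\Sigma$ into the waists $T_i=\{|s_i|\leq1\}$, the leaves $\Sigma_i=\{s_i\leq-1\}$, and the central sheet $\Sigma_0=\bigcap_i\{s_i\geq1\}$.

Let $\chi(s)$ be smooth, equal to $0$ near $(-\infty,-1]$ and to $1$ near $[1,\infty)$, and let $\kappa=\int\chi'^2$. We define $U^0:\Sigma\to N$ by
$$U^0=u\circ\phi_j\ \hbox{ on }\Sigma_j,\qquad \bx\circ U^0=\chi\,\bx\circ u+(1-\chi)\,\bx\circ u\circ\phi_i\ \hbox{ on }T_i .$$

Let $r_0=K^{-2}$, and call $\{|z|\leq r_0,\ |w|\leq r_0\}$ the $i$-th neck. We use a conformal metric $\hat g$ on $\Sigma$ which equals $ds^2+d\vartheta^2$ on the necks and $r_0^{-2}\phi_j^*\gamma$ on the rest of $\Sigma_j$, with a smooth interpolation where $|z|$ or $|w|$ lies in $[r_0,2r_0]$. It has uniformly bounded geometry, and its volume and diameter are $O(1)$. All derivatives of $U^0$ are bounded in this metric. Norms refer to $\hat g$ unless otherwise stated, and $\|\cdot\|$ is the $H^1$ norm.

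For a vector-valued function $\Xi$ on $T_i$, let $\ell_i\Xi$ be the orthogonal projection on $V_{p_i}$ of $\frac1\theta\int_{T_i}\chi'\partial_s\Xi$. Fix an isometric embedding $\iota$ of a neighborhood of $u(\Sigma)$ into a Euclidean space. For $v:\Sigma\to N$, set
$$\mathcal P(v)=\Big(\int_\Sigma\langle\iota\circ v-\iota\circ u,d\iota(Z_k)\rangle\,dA_\gamma\Big)_k .$$
For $U$ close to $U^0$ we define
\begin{equation}\label{defF}
F_a(U)=E(U)-\frac{\theta}{2\kappa}\sum_{i=1}^K|\ell_i(\bx\circ U)+\tau_i|^2+\frac12\sum_{j=0}^K|\mathcal P(U\circ\phi_j^{-1})|^2 .
\end{equation}
The first penalty prescribes the flux through the necks, and so decouples the sheets. The second one removes the conformal invariance of each sheet. Finally we set
\begin{equation}\label{defPhi}
\begin{split}
\Phi(a)={}&\sum_i\Big(-2\RE\lambda_i+\tau_i\cdot y_i+\frac12|\tau_i|^2\log|\lambda_i|-\tau_i\cdot R(p_i)\tau_i\Big)\\
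&-\frac12\sum_{i\neq j}\tau_i\cdot\bG(p_i,p_j)\tau_j .
\end{split}
\end{equation}

\begin{prop}\label{reduction}
For $K$ large and $a\in\mathcal A$, $F_a$ has a unique critical point $U(a)=\Exp_{U^0}X$ with $\|X\|_{W^{1,3}}\leq\eps^{1/2}$. It satisfies $\|X\|_{W^{1,3}}=O(\eps)$. The function $\mathcal E(a)=F_a(U(a))$ is smooth and has the following properties.
\begin{enumerate}[\rm(i)]
\item For fixed $p$, its derivatives of any given order in $(\tau,y,\log\lambda)$ are $O(1)$.
\item $\mathcal E(a)=(K+1)E(u)+\theta\Phi(a)+O(\eps^{5/2})$.
\item If $d\mathcal E(a)=0$, then $U(a)$ is a critical point of $E$ and an immersion, and its area is $\mathcal E(a)$.
\end{enumerate}
\end{prop}

\subsection{The linearized problem}

Let $\mathfrak r$ and $\mathcal H$ be the differential and the Hessian at $0$ of $X\mapsto F_a(\Exp_{U^0}X)$. On the waists, $dU^0$ and $\bx\circ U^0$ are $O(\eps)$. Outside $\Sigma_j$, the area density of $\phi_j^*\gamma$ relative to $\hat g$ is $O(\eps^2)$, so that $\mathcal P(U^0\circ\phi_j^{-1})=O(\eps^2)$. We identify $\Sigma_j$ with a subset of $(\Sigma,\gamma)$ through $\phi_j$, and we write $\mathcal B_j$ for the form $\mathcal B$ with all integrals restricted to this subset. Then
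\begin{equation}\label{hess}
\mathcal H(X,Y)=\sum_{j=0}^K\mathcal B_j(X,Y)+\sum_{i=1}^K\int_{T_i}\nabla X^\sharp\cdot\nabla Y^\sharp+O(\eps)\|X\|\|Y\|,
\end{equation}
where $X^\sharp=X-\kappa^{-1}\chi\,\ell_iX$. Here we used the identity $\int_{T_i}|\nabla X^\sharp|^2=\int_{T_i}|\nabla X|^2-\frac\theta\kappa|\ell_iX|^2$.

\begin{lem}\label{linear}
The operator $\mathcal H$ is invertible from $H^1$ to $(H^1)^*$ and from $W^{1,3}$ to $(W^{1,3/2})^*$. In both cases the inverse has norm $O(1)$.
\end{lem}

{\it Proof of Lemma \ref{linear} :}\\

Let $|X|_0^2=\sum_j\int_{\Sigma_j}|X|^2dA_\gamma$. The necks have length $O(1)$. So the Poincar\'e inequality bounds the $H^1(\hat g)$ norm of $X$ on $\Sigma_j$, and its traces on $\{s=\pm1\}$, in terms of $\|\nabla X\|_{L^2(\Sigma_j)}$ and $|X|_0$. These traces and $\|\nabla X^\sharp\|_{L^2(T_i)}$ control $\ell_iX$, hence the $H^1$ norm of $X$ on $T_i$. Since $b(X,X)\geq\frac12|\nabla X|^2-C|X|^2$ in the metric $\gamma$, \eqref{hess} gives
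\begin{equation}\label{garding}
\|X\|^2\lesssim|\mathcal H(X,X)|+|X|_0^2 .
\end{equation}

We estimate $|X|_0$ by duality. For each $j$, let $Y_j$ be the solution on the whole of $(\Sigma,\gamma)$ of $\mathcal B(Y_j,\cdot)=\int_{\Sigma_j}\langle X,\cdot\rangle dA_\gamma$. By Lemma \ref{green} and elliptic regularity, $\|Y_j\|_{W^{1,4}(\gamma)}\leq C|X|_0$. Extend $X|_{\Sigma_j}$ over the adjacent waists by $\chi X$ if $j=0$, by $(1-\chi)X$ otherwise, and by zero beyond. This extension has $H^1(\gamma)$ norm $O(\|X\|)$, and we use it as a test field. The complement of $\Sigma_j$ has area $O(\eps^2)$, so H\"older's inequality gives
$$\sum_j\mathcal B_j(X,Y_j)=|X|_0^2+O(\eps^{1/2})|X|_0\|X\| .$$

Let $Y=Y_j$ on $\Sigma_j$ and $Y=\chi Y_0+(1-\chi)Y_i$ on $T_i$. Then $\|Y\|\lesssim|X|_0$. By Morrey's inequality, $Y|_{T_i}$ has the form $f_1+\chi f_2$ with constants $f_1,f_2\in V_{p_i}$, up to $O(\eps^{1/2})|X|_0$ in $H^1(T_i)$. Now $\nabla(f_1+\chi f_2)^\sharp=0$. Therefore $\mathcal H(X,Y)=|X|_0^2+O(\eps^{1/2})|X|_0\|X\|$, that is,
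$$|X|_0\lesssim\|\mathcal HX\|_{(H^1)^*}+\eps^{1/2}\|X\| .$$
With \eqref{garding} we get $\|X\|\lesssim\|\mathcal HX\|_{(H^1)^*}$. As $\mathcal H$ is symmetric, it is invertible. The second assertion follows from the local $W^{1,3}$ estimates on balls of fixed $\hat g$-radius, since the penalties have smooth densities of size $O(1)$.
\hfill$\diamondsuit$

\subsection{Solving the penalized problem}\ \\

{\it Proof of Proposition \ref{reduction} :}\\

\textit{STEP 1: Existence and (i).} The differential of $X\mapsto F_a(\Exp_{U^0}X)$ is a smooth map from a ball of $W^{1,3}\subset C^0$ to $(W^{1,3/2})^*$, whose derivatives are $O(1)$. The map $U^0$ is a critical point of $E$ away from the waists, so $\mathfrak r=O(\eps)$. Lemma \ref{linear} and the contraction principle give the unique critical point $X$, with
\begin{equation}\label{second}
X=-\mathcal H^{-1}\mathfrak r+O(\eps^2),\qquad\mathcal E(a)=F_a(U^0)-\tfrac12\mathfrak r(\mathcal H^{-1}\mathfrak r)+O(\eps^3).
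\end{equation}
It is smooth by elliptic regularity, and its derivatives are $O(1)$.

Near a given parameter $a_0$, we work in the chart centered at the map $U^0$ of $a_0$. Only the penalties depend on $a$. After a change of variables in $\mathcal P$, they are built from integrals of $U$ against densities which depend smoothly on $a$. The implicit function theorem and the uniqueness of $X$ show that $U(a)$ is smooth in $a$. If $p$ is fixed, a change of $(y,\log\lambda)$ translates the variable $s$ and composes $\phi_i$ on the left with a M\"obius map, with bounded derivatives. So all derivatives of $F_a$ in $(\tau,y,\log\lambda,X)$ are $O(1)$, and implicit differentiation gives (i).\\

\textit{STEP 2: The linear solution.} Let $p_i'$ be the point where $z_{p_i}=y_i$. We regard $\tau_i$ as a vector at $u(p_i')$ through the chart $\bx$, and set
$$h_0=\sum_i\bG(\cdot,p_i)\tau_i,\qquad h_i=-\big(\bG(\cdot,p_i')\tau_i\big)\circ\phi_i .$$
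By Lemma \ref{green}, we have $h_0=-\tau s+c^++O(\eps^{3/2})$ and $h_i=-\tau s+c^-+O(\eps^{3/2})$ in $C^1(T_i)$, where $c^\pm\in V_{p_i}$ and
\begin{equation}\label{cpm}
c^+-c^-=-\tau_i\log|\lambda_i|+2R(p_i)\tau_i+\sum_{j\neq i}\bG(p_i,p_j)\tau_j .
\end{equation}
Let $\beta$ be a cut-off function equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. We define a smooth field $\tilde X$ by
$$\tilde X=\begin{cases}h_0+\sum_i\beta(|z_i|)w_i&\hbox{on }\Sigma_0,\\ \chi(h_0+w)+(1-\chi)(h_i+z)&\hbox{on }T_i,\\ h_i+\beta(|w|)z&\hbox{on }\Sigma_i.\end{cases}$$
With $\Xi^0=\bx\circ U^0$ and $\bj=c^+-c^--y$, we have in $C^1(T_i)$
$$\Xi^0+\tilde X=\Xi+O(\eps^{3/2}),\qquad\Xi:=z+w-\tau s+y+c^-+\chi\bj .$$

Consider the flat functional $\mathcal T(\Xi)=\frac12\int_{T_i}|\nabla\Xi|^2-\frac\theta{2\kappa}|\ell_i\Xi+\tau|^2$, and write $\oint_\pm$ for the integral in $\vartheta$ on $\{s=\pm1\}$. The functions $z$ and $w$ are harmonic, with $\partial_sz=z$ and $\partial_sw=-w$. Their means in $\vartheta$ are orthogonal to $V_{p_i}$. In case (b), so are their $\vartheta$-derivatives on $\partial\Sigma$. Since $\ell_i\Xi+\tau=\kappa\bj$, the terms in $\bj$ cancel in the first variation, and
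\begin{equation}\label{dT}
d\mathcal T(\Xi)Y=\oint_+(z-w-\tau)\cdot Y-\oint_-(z-w-\tau)\cdot Y .
\end{equation}
Integrating by parts on the sheets, where $u$ is critical, gives
\begin{equation}\label{resid}
\mathfrak r(Y)=\sum_i\Big(d\mathcal T(\Xi^0)Y-\oint_+z\cdot Y-\oint_-w\cdot Y\Big)+O(\eps^2)\|Y\| .
\end{equation}
In the same way, the equations satisfied by the $h_j$ give
\begin{equation}\label{sheets}
\sum_j\mathcal B_j(\tilde X,Y)=\sum_i\Big(\oint_+(w+\tau)\cdot Y+\oint_-(z-\tau)\cdot Y\Big)+O(\eps^{3/2})\|Y\| .
\end{equation}
Here the terms $\beta w$ and $\beta z$ produce only errors $O(\eps^2)$ besides the boundary terms. This follows from \eqref{density}, because $|z||w|=|\lambda|$ and because these terms are $O(\eps^2)$ where $\beta'\neq0$.

By \eqref{hess}, \eqref{dT}, \eqref{resid} and \eqref{sheets}, all the boundary terms cancel in $\mathfrak r+\mathcal H\tilde X$, which is therefore $O(\eps^{3/2})$ in $(H^1)^*$. Lemma \ref{linear} and \eqref{second} yield
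\begin{equation}\label{close}
\|X-\tilde X\|=O(\eps^{3/2}),\qquad\mathcal E(a)=F_a(U^0)+\tfrac12\mathfrak r(\tilde X)+O(\eps^{5/2}).
\end{equation}

\textit{STEP 3: Proof of (ii).} Each neck removes from the sheets two disks, or half-disks, of radius $e|\lambda|^{1/2}$. Hence
$$F_a(U^0)=(K+1)E(u)+\sum_i\big(\mathcal T(\Xi^0)-\theta e^2|\lambda|\big)+O(\eps^3).$$
As $\mathcal T$ is quadratic,
$$\mathcal T(\Xi^0)+\tfrac12d\mathcal T(\Xi^0)\tilde X=\mathcal T(\Xi)-\tfrac12d\mathcal T(\Xi)\tilde X+O(\eps^{5/2}).$$
By \eqref{dT} and \eqref{resid}, the contribution of the $i$-th neck to $\mathcal E(a)$ is thus
$$\mathcal T(\Xi)-\theta e^2|\lambda|-\frac12\oint_+(2z-w-\tau)\cdot\tilde X-\frac12\oint_-(2w-z+\tau)\cdot\tilde X+O(\eps^{5/2}).$$
Up to $O(\eps^{3/2})$, $\tilde X$ equals $w+c^+-\tau$ on $\{s=1\}$ and $z+c^-+\tau$ on $\{s=-1\}$. Using $z\cdot w=\RE\lambda$, we find, up to $O(\eps^{5/2})$,
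\begin{align*}
\mathcal T(\Xi)&=\theta\big((e^2-e^{-2})|\lambda|+|\tau|^2-\tau\cdot\bj\big),\\
\oint_+(2z-w-\tau)\cdot\tilde X&=\theta\big(2\RE\lambda-e^{-2}|\lambda|-\tau\cdot c^++|\tau|^2\big),\\
\oint_-(2w-z+\tau)\cdot\tilde X&=\theta\big(2\RE\lambda-e^{-2}|\lambda|+\tau\cdot c^-+|\tau|^2\big).
\end{align*}
So this contribution is $\theta\big(-2\RE\lambda+\tau\cdot y-\frac12\tau\cdot(c^+-c^-)\big)+O(\eps^{5/2})$. With \eqref{cpm}, this proves (ii).\\

\textit{STEP 4: Proof of (iii).} Let $d\mathcal E(a)=0$ and $U=U(a)$. Then $\partial_aF_a(U)=0$, where $U$ is held fixed. Differentiating in $\tau_i$ gives $\ell_i(\bx\circ U)+\tau_i=0$. From now on these penalties do not contribute to any first derivative.

The map $(p_i,y_i,\lambda_i)\mapsto\phi_i$ is a local diffeomorphism into the anti-M\"obius transformations. Indeed, $p_i$ is a fixed point of $-\phi_i$ on $\Gamma$ whose multiplier has modulus comparable to $1/|\lambda_i|$. It therefore depends smoothly on $\phi_i$, and then so do $y_i$ and $\lambda_i$. So we may vary $\phi_i$ alone to $e^{tZ}\circ\phi_i$, for any $Z\in\mathfrak g$. The map $v=U\circ\phi_i^{-1}$ tends to $u$ in $L^1(\gamma)$ as $K\to\infty$. Changing variables in $\mathcal P$, we get
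\begin{equation}\label{gauge}
\frac d{dt}\Big|_{t=0}\mathcal P(v\circ e^{-tZ})=-\Pi(du(Z))+o(1)|Z| .
\end{equation}
This linear map of $Z$ is invertible, so $\mathcal P(U\circ\phi_i^{-1})=0$ for $i\geq1$.

Next we differentiate $F_a(U\circ e^{-tZ})$ at $t=0$. The result is zero because $U$ is critical for $F_a$. Since $E$ is conformally invariant, \eqref{gauge} with $v=U$ gives $\mathcal P(U)=0$. All the penalties vanish, so $dE(U)=0$ and $\Area(U)=E(U)=\mathcal E(a)$.

It remains to exclude branch points. All derivatives of $X-\tilde X$ are $O(1)$, so by \eqref{close} and interpolation, $\|X-\tilde X\|_{C^1}=O(\eps^{5/4})$. Outside the necks, $|dU^0|\geq r_0$ up to a constant, while $d\tilde X=O(\eps)$. On the half $\{s\geq0\}$ of a neck we have $|z|\geq\eps/K$, and \eqref{pole} gives
$$\partial_\vartheta(\bx\circ U)=\sqrt{-1}\,(z+\beta w)+o(|z|).$$
Moreover $|z+\beta w|\geq|z|$, because $\RE\lambda>0$. The other half is symmetric. Hence $dU$ never vanishes, and the conformal map $U$ is an immersion.
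\hfill$\diamondsuit$

\section{Proof of Theorem \ref{main}}

For $(p,q)\in\mathcal R$ we write $\tau_i=tq_i+\sigma_i$, with $t>0$ and $\sigma_i\in\KK$. We denote by $\xi=(t/\eps,\sigma/\eps,y/\eps,\lambda/\eps^2)$ the remaining variables, suitably rescaled.\\

\textit{STEP 1: The critical point of $\Phi$ in $\xi$.} The variable $y$ enters \eqref{defPhi} only through $\sum\sigma_i\cdot y_i$. So criticality in $y$ means $\sigma=0$, and criticality in $\sigma$ then determines $y$, with $|y_i|\leq C\sqrt K\,t\log K$. When $\sigma=0$, criticality in $\lambda_i$ means $\lambda_i=t^2|q_i|^2/4$. For these values, by \eqref{defW},
$$\Phi=-\tfrac12t^2\big(W(p,q)-\log t^2\big).$$
This function of $t$ is critical at $t^2=e^{W-1}$, where its value is $-\frac12e^{W-1}$ and its second derivative is $2$.

We obtain a critical point $\xi_0(p,q)$, which is continuous in $(p,q)$. On $\mathcal R$, $t$ is comparable to $\eps$. By Proposition \ref{separation}, a ball of radius $K^{-C}$ around $\xi_0$ consists of parameters in $\mathcal A$.

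The Hessian of $\eps^{-2}\Phi$ at $\xi_0$ has entries $O(1)$. We invert it by eliminating in turn the dual pair $(\sigma,y)$, then $\lambda$, and finally $t$. The second derivatives of $\Phi$ in the real and imaginary parts of $\lambda_i$ are $\mp|\tau_i|^2/(2\lambda_i^2)$, with no mixed term. So each pivot has inverse $O(1)$, and the inverse of the Hessian is $O(1)$. The higher derivatives of $\eps^{-2}\Phi$ in $\xi$ are also $O(1)$.\\

\textit{STEP 2: The critical point of $\mathcal E$ in $\xi$.} By Proposition \ref{reduction}, the function
$$\eps^{-2}\big(\mathcal E-(K+1)E(u)-\theta\Phi\big)$$
is $O(\eps^{1/2})$, and its derivatives of order $30$ in $\xi$ are $O(\eps^{-2})$. We apply the interpolation inequality along segments, so that no constant depends on the dimension. Since $\frac12\cdot\frac{28}{30}-2\cdot\frac2{30}>\frac14$, its first and second derivatives in $\xi$ are $O(\eps^{1/4})$ near $\xi_0$.

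By the contraction principle, $\mathcal E(p,q,\cdot)$ has a unique critical point $\xi(p,q)$ within distance $\eps^{1/8}$ of $\xi_0(p,q)$, and it is nondegenerate. By the implicit function theorem, $\xi(p,q)$ is continuous on $\mathcal R$ and smooth in its interior. Moreover,
\begin{equation}\label{final}
\mathcal E(p,q,\xi(p,q))=(K+1)E(u)-\frac\theta2e^{W(p,q)-1}+O(\eps^{9/4}).
\end{equation}

\textit{STEP 3: Conclusion.} We maximize the left side of \eqref{final} over the compact set $\mathcal R$. Where $W=-L+K^{-2}$, the explicit part of the right side is smaller than its maximum by at least $c\eps^2K^{-2}$. This is much larger than the error, so $W<-L+K^{-2}$ at the maximum point. By Proposition \ref{separation}, the constraints $\dist(p_i,p_j)\geq\rho$ are not active there either. The maximum is therefore interior, and $\mathcal E$ is critical in $(p,q,\xi)$.

These variables are local coordinates on $\mathcal A$. By Proposition \ref{reduction}(iii), we get a minimal immersion $U_K=U(a)$. Its area is given by \eqref{final}, and its image lies within $O(\eps)$ of $u(\Sigma)$. Since $\eps\leq e^{-cK}$, the theorem follows after decreasing $c$.
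\hfill$\diamondsuit$

\section{Generic bodies, generic metrics and ellipsoids}

We begin with two remarks. First, by unique continuation, a minimal immersion of a closed surface is the composition of a covering with an immersion which is injective almost everywhere. The same is true of a free boundary minimal immersion into a convex body. For a sphere this covering has degree at most $2$, and for a disk it has degree $1$. Hence the areas of the images of the $U_K$ tend to infinity, and infinitely many of them are distinct. In a convex body, the disks $U_K$ stay inside by the convex hull property.

Second, suppose that $Q_t=Q\pm tP$, where $P(X,X)$ is the integral of $|X|^2$ against a continuous nonnegative weight. Assume that the weight is positive on some open subset of $\Sigma$ or some arc of $\partial\Sigma$. By unique continuation, $P$ is positive definite on $\ker Q$. So $Q_t$ is nondegenerate for small $t>0$.\\

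{\it Proof of Theorem \ref{thconvex} :}\\

An immersed free boundary minimal disk $u$ in a convex body is unstable along $\partial\D$. Indeed, the normal projections $X_k$ of the vectors of an orthonormal basis of $\R^n$ solve $\Delta X_k+\mathcal VX_k=0$, and $\sum|X_k|^2=n-2$ is constant. Integrating by parts,
$$\sum_kQ(X_k,X_k)=-\int_{\partial\D}\operatorname{tr}_\nu\II<0 .$$
By Theorem \ref{main}, it is enough to prove that the set of bodies containing a nondegenerate immersed disk is open and dense. By the implicit function theorem, such a disk persists under $C^4$-small perturbations of the body. This gives openness, and it allows us to prove density with bodies of large finite regularity.

Call an open arc $I\subset\partial\D$ \emph{simple} if $u|_I$ is injective and $u^{-1}(u(I))=I$. For $n=3$, every convex body contains an embedded free boundary minimal disk \cite{GJ}. For $n\geq4$, Proposition \ref{unbranch} provides a nearby body containing an immersed disk with a simple arc. In both cases, let $\varrho$ be a defining function of the body, and replace it with $\varrho+t\beta\dist(\cdot,u(I))^2$. Here $\beta\geq0$ is a cut-off function at a point of $u(I)$. The disk remains a free boundary disk, and $Q$ becomes $Q-tP$ with $P$ as above. So the disk is nondegenerate for small $t>0$.
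\hfill$\diamondsuit$\\

{\it Proof of Theorem \ref{thsphere} :}\\

The existence of a nondegenerate unstable immersed minimal sphere is an open condition on the metric. A metric is bumpy if its closed minimal surfaces are nondegenerate, and such metrics are dense \cite{Wh}. A bumpy three-sphere contains an embedded minimal sphere of index one \cite{KL}. With Theorem \ref{main}, this settles the case $n=3$.

Let $n\geq4$. By \cite{SU}, every metric on $\mathbb{S}^n$ admits a branched minimal sphere. It covers a prime branched minimal surface, that is, one which is not a multiple cover. By the Riemann--Hurwitz formula this is a sphere or a projective plane. By Moore's theorem \cite{Mo}, for a dense set of metrics all prime closed minimal surfaces are free of branch points. Such a metric therefore admits an immersed minimal sphere $u$.

If the isotropic curvature is positive, the energy index of $u$ is at least $(n-3)/2>0$ by \cite{MM}. So $Q$ takes negative values, by \eqref{EMid}. Let $\beta\geq0$ be a cut-off function at a point where $u(\Sigma)$ is embedded, and multiply the metric by $\exp(t\beta\dist(\cdot,u(\Sigma))^2)$. The sphere remains minimal, and $Q$ becomes $Q+tP$. For small $t>0$ it is nondegenerate and unstable, so Theorem \ref{main} applies.
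\hfill$\diamondsuit$\\

{\it Proof of Corollary \ref{ellipsoid} :}\\

Let $u$ parametrize the section by the span of the first $d+1$ axes. This is a planar disk of $\Omega$ if $d=1$, and a totally geodesic sphere of $\partial\Omega$ if $d=2$. The coordinate vectors $e_j$, $j>d+1$, form a parallel frame of $\nu$ which diagonalizes $Q$, and
$$Q(fe_j,fe_j)=\int_\Sigma|\nabla f|^2-a_j^{-2}\int_\Gamma\omega f^2 .$$
Here $\omega=(\sum a_k^{-4}x_k^2)^{-1/2}$ for the disk. For the sphere, $\omega$ is this function times the mean curvature (the sum of the principal curvatures) of the section in $\R^3$. Constant functions $f$ show that $u$ is unstable along $\Gamma$.

Consider the eigenvalues of $\int_\Sigma|\nabla f|^2$ with respect to $\int_\Gamma\omega f^2$. For $k\leq d+1$, the coordinate $x_k$ is an eigenfunction with eigenvalue $a_k^{-2}$. Let $f$ be an eigenfunction for the first nonzero eigenvalue, chosen even or odd in each coordinate. By Courant's theorem it has exactly two nodal domains.

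If $f$ were even in all coordinates, each nodal domain would contain a closed curve invariant under $x\mapsto-x$. On the sphere, two such curves meet. On the disk, each of them surrounds or contains $0$, so $f(0)$ would have both signs by the maximum principle. Hence $f$ is odd in some $x_k$. It then has a sign on $\{x_k>0\}$, so it is not orthogonal to $x_k$. The first nonzero eigenvalue is therefore $a_{d+1}^{-2}$. By assumption $0<a_j^{-2}<a_{d+1}^{-2}$ for $j>d+1$, so $u$ is nondegenerate and Theorem \ref{main} applies.
\hfill$\diamondsuit$

\appendix
\section{Removing branch points}

\begin{prop}\label{unbranch}
Let $n\geq4$ and $k\geq 10$. Every convex body of $\R^n$ is a $C^k$ limit of bodies of class $C^k$, each of which contains an immersed free boundary minimal disk with a simple arc.
\end{prop}

{\it Proof :}\\

We may assume that the body is $\{\varrho\leq0\}$, with $\varrho$ real-analytic and strictly convex near it. It contains a nonconstant branched free boundary minimal disk $u$, by \cite{F} or \cite[Corollary 1.1]{LP}. This map extends analytically across $\partial\D$. As $\varrho\circ u$ is subharmonic, the interior of the disk lies in $\{\varrho<0\}$, and there is no boundary branch point by the Hopf lemma.

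Identifying the points where $u$ parametrizes the same germ of surface factors $u$ through a branched covering \cite{GOR}. The quotient is a disk by the Riemann--Hurwitz formula, so we may assume that $u$ is prime. If the analytic curve $u|_{\partial\D}$ had infinitely many double points, two arcs would have the same image. The two sheets would then have the same Cauchy data and would coincide. So there is a simple arc $I$. Let $I_0\Subset I$ be an open arc, and let $A=\partial\D\setminus I_0$.\\

\textit{STEP 1: Nearby immersions.} Write $\partial_\zeta u=PF$, where $P$ is a polynomial, and $F$ is holomorphic and nowhere zero near $\overline\D$, with $F\cdot F=0$ for the complex bilinear product. Choose a null vector $a\in\C^n$ with $a\cdot F\neq0$ at the zeros of $P$. Since $n\geq4$, it lies in an isotropic plane spanned by $a$ and some $b$. The antisymmetric matrix $\Theta_0=a\wedge b$ satisfies $\Theta_0^2=0$, and $\Theta_0F\neq0$ at the zeros of $P$. So for $\delta\neq0$, the vector $(P+\delta\Theta_0)F$ is null and nowhere zero.

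Let $l=k+5$. For $c\in\R^n$ and a holomorphic map $\Theta:\D\to\mathfrak{so}(n,\C)$ with trace in $H^l(\partial\D)$, we set
$$v=c+2\RE\int_0^\zeta e^{\Theta}(P+\delta\Theta_0)F\,d\zeta .$$
This map is conformal and harmonic, and it is an immersion if $\delta\neq0$. It equals $u$ at $(\delta,\Theta,c)=(0,0,u(0))$.\\

\textit{STEP 2: The boundary condition on $A$.} Let $(e_\alpha)$ be a frame of $\nu$ along $\partial\D$, and let $e_\alpha(v)$ be its projection on the normal spaces of $v$. The free boundary condition is the vanishing of
$$\big(\varrho(v),\ (\nabla\varrho(v)\cdot e_\alpha(v))_\alpha\big)\in H^{l+1}\times(H^l)^{n-2}.$$
We claim that the linearization in $(\Theta,c)$ at $u$ is onto, after restriction to $A$.

The variations are $X=c'+2\RE\int Y$, where $Y=P\,\Theta F$ runs over all holomorphic sections of the bundle $PF^\perp$ of rank $n-1$. Let $\bn$ be the normal to the body. Differentiate the first component along $\partial\D$. Up to nonzero factors and terms of order zero in $X$, the linearization becomes
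$$\RE(\sqrt{-1}\,\zeta Y\cdot\bn),\qquad\RE(\zeta Y\cdot e_\alpha).$$
The map $Y\mapsto(Y\cdot\bn,Y\cdot e_\alpha)$ is an isomorphism from $F^\perp$ to $\C^{n-1}$. So this is an elliptic Riemann--Hilbert problem. Its range has finite codimension on $\partial\D$, and hence on $A$.

The range is also dense on $A$. Given smooth data, prescribe the $n-1$ real parts above so as to satisfy the linearized equations, and take the imaginary parts equal to zero. This expresses $Y$ as an affine function of $X$. The relation $\partial_\vartheta X=2\RE(\sqrt{-1}\,\zeta Y)$ is then a linear ordinary differential equation along $A$, which we solve with the initial value of $X\cdot\bn$ required by the data. Write the resulting $Y$ as $P\Theta F$ with $\Theta$ smooth on $A$. Since $A$ is a proper arc, polynomials are dense in $H^l(A)$, so we may approximate $\Theta$ by holomorphic maps. This proves the claim.\\

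\textit{STEP 3: Conclusion.} By the implicit function theorem, for small $\delta\neq0$ there are minimal immersions $v_\delta$ which satisfy the free boundary condition on $A$ and converge to $u$ in $C^{k+4}(\overline\D)$. After shrinking $I$ slightly, it is a simple arc for $v_\delta$. Prescribe the $1$-jet of a new defining function along $v_\delta(I)$, so that it vanishes there with gradient parallel to the conormal. This requires a change of $\varrho$ which is supported near $u(\overline{I_0})$ and tends to $0$ in $C^k$. The map $v_\delta$ is a free boundary minimal disk in the resulting body.
\hfill$\diamondsuit$

\end{document}
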